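\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\uu}{\langle u\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\QL}{Q_{\rm L}}
\newcommand{\QB}{Q_{\rm B}}
\newcommand{\Qs}{Q_{\rm s}}
\newcommand{\Qns}{Q_{\rm ns}}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Hard potentials and polynomial decay]{Well-posedness for the Landau and
Boltzmann equations with hard potentials, vacuum, and polynomially decaying data}
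\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local well-posedness of the spatially inhomogeneous Landau and non-cutoff
Boltzmann equations with hard potentials for large data that decay only polynomially
in velocity. No lower bound is imposed, so the data may contain vacuum. The proof
covers all $\gamma\in[-2,1]$ and $s\in(0,1)$. It rests on the Carleman decomposition
and on trading a weighted $L^\infty$ bound for moments of derivatives. For the Landau
equation that trade is borderline, and we close it by showing that the density of a
solution dominates a power of its own second derivatives at positive times. The same
estimates give a short proof of the global stability of vacuum, for both equations,
with polynomial weights and for every $\gamma\in(-2,1]$.
\end{abstract}

\maketitle

\section{Introduction}

The Boltzmann and Landau equations describe a dilute gas or a plasma through the
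density $f(t,x,v)\geq0$ of particles with position $x\in\Omega$ and velocity
$v\in\R^3$. Here $\Omega$ is $\T^3$ or $\R^3$. Both equations have the form
\be\label{e.main}
 \partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0,\cdot,\cdot)=\fin\geq0 .
\ee
The Boltzmann operator is
\[
 \QB(g,f)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|^\gamma\, b(\cos\theta)
 \big(g(v_*')f(v')-g(v_*)f(v)\big)\dd\sigma\dd v_*,
\]
where $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$ and
$\cos\theta=\sigma\cdot\frac{v-v_*}{|v-v_*|}$. We assume only that $b$ is measurable and
\[
 0\leq b(\cos\theta)\leq C_b\,\theta^{-2-2s}\qquad\text{for some }s\in(0,1),
\]
which includes both non-cutoff and cutoff kernels. The Landau operator is
\[
 \QL(g,f)=\nabla_v\cdot\int_{\R^3}a(v-u)\big(g(u)\nabla f(v)-f(v)\nabla g(u)\big)\dd u,
 \qquad a(z)=|z|^\gamma\big(|z|^2I-z\otimes z\big).
\]
Our main interest is in hard potentials, $\gamma\in[0,1]$.

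Classical solutions of \eqref{e.main} have been studied in the spatially homogeneous
setting, near equilibrium, near vacuum, and for short times with large data. This
paper concerns the last two regimes, and we review only those.

The local theory for the non-cutoff Boltzmann equation began with Alexandre, Morimoto,
Ukai, Xu, and Yang \cite{AMUXY}, who used a time-dependent Gaussian weight to absorb
the growth of the collision operator in $v$. For soft potentials, Gaussian decay was
relaxed to polynomial decay by Morimoto and Yang \cite{MY}, by Henderson, Snelson, and
Tarfulea \cite{HSTb,HSTc}, and by Henderson and Wang \cite{HW}. For hard potentials,
Li, Li, and Xu \cite{LLX} recently announced a result with polynomial decay. It uses
hypoellipticity and is conditional on pointwise bounds for the hydrodynamic quantities.

Less is known for the Landau equation. Polynomial weights were used in the Coulomb case
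by He and Yang \cite{HY}. For general soft potentials, the local theory either assumes
Gaussian decay \cite{HSTl} or needs a lower bound on the data for uniqueness
\cite{HSTr}. For hard potentials, Chaturvedi \cite{Ch1} works in $H^{10}$ with an
exponential weight, and Snelson and Taylor \cite{ST} with stretched exponential weights.
Golding, Henderson, and Silvestre \cite{GHS} point out that no local well-posedness
result with polynomial weights is available for the Landau equation with
$\gamma\in[0,1]$, and they suggest that their weighted $L^\infty$ estimate may help to
obtain one.

The question matters because the known a priori estimates are stated with polynomial
weights. This is so for the conditional regularity theorem of Imbert and Silvestre
\cite{IS} and for the pointwise bounds of \cite{GHS}. To continue a solution using such
estimates, one has to be able to restart it from polynomially decaying data.

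Our main theorem resolves this problem for both equations. Write $\vv^2=1+|v|^2$, and
let $L^{p,m}$ and $H^{k,n}$ be the Lebesgue and Sobolev spaces on $\Omega\times\R^3$
with weights $\vv^m$ and $\vv^n$. Set
\[
 X=X^{k,n,m}=H^{k,n}\cap L^{\infty,m}\cap L^1,\qquad
 \|f\|_X^2=\|f\|_{H^{k,n}}^2+\|f\|_{L^{\infty,m}}^2+\|f\|_{L^1}^2,
\]
and $\cS=\bigcap_{i,j}H^{i,j}$. On the torus the $L^1$ norm is redundant.

\begin{theorem}\label{t.main}
Let $Q$ be $\QL$ or $\QB$, with $\gamma\in[-2,1]$. Let $k,n\geq10$ be integers and let
$m$ be sufficiently large depending on $k$, $n$, and $s$. For every $0\leq\fin\in X$
there is $T>0$, depending only on $\|\fin\|_X$, $k$, $n$, $m$, $s$, and $C_b$, such that
\eqref{e.main} has a unique nonnegative classical solution $f\in L^\infty([0,T];X)$. It
satisfies
\[
 \sup_{t\in[0,T]}\|f(t)\|_X\lesssim\|\fin\|_X,
\]
and, on bounded subsets of $X$, it depends on $\fin$ in a Lipschitz way in $L^{2,n}$. If
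also $\fin\in\cS$, then $f(t)\in\cS$ for all $t\in[0,T]$.
\end{theorem}

No positivity is assumed. To our knowledge, for the Landau equation with vacuum the
theorem is new also when $\gamma\in(-2,0)$. The threshold for $m$ is very large, and we
have not tried to optimize it.

We follow the scheme of Henderson and Wang \cite{HW}, which builds on \cite{HSTb}. The
Carleman decomposition writes $Q(g,\cdot)$ as a diffusion in $v$, whose kernel is
controlled by a weighted $L^\infty$ norm of $g$, plus a term of order zero. A comparison
argument propagates the $L^{\infty,m}$ norm. By interpolation, any term with strictly
fewer than $k$ derivatives may then lose a fixed number of moments. The term with too
many derivatives is handled by symmetrization. Two obstacles appear when one leaves the
very soft range treated in \cite{HW}.

The first is that $Q(f,\partial^kf)$ and $Q(\partial^kf,f)$ each lose $\gamma$ moments at
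top order. However, the leading parts of both are proportional to the same integral of
$f\geq0$, and their sum has a favorable sign. This requires no lower bound on $f$, and
it removes the obstacle for both equations.

The second is specific to the Landau equation, where the diffusion has order exactly
two. After symmetrization, one is left with terms such as
\be\label{e.bad}
 \int\vv^{2n}\,(a*\partial_x^2f)\,\nabla_v\partial^{k-1}f\cdot\nabla_v\partial^{k-1}f\dd v\dd x .
\ee
These lose up to three moments and have no derivative to spare. They cannot be absorbed
by the dissipation at a point where the density $\rho=\int f\dd v$ vanishes and
$\partial_x^2\rho$ does not, and nonnegativity of $f$ does not exclude such points. We
show that the equation excludes them: at positive times, $\rho$ is bounded below by a
fixed power of $\|D_x^2f\|_{L^1_v}$ (Proposition \ref{p.fill}). The reason is that a
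nondegenerate zero of $f$, followed backward in time, would force $f$ to be negative.
That vacuum fills instantly is known from \cite{HSTl}. What we need, and prove, is a
bound that is local in $x$ and polynomial in all quantities.

Our estimates tolerate a time-dependent factor in front of $Q$. This has a global
consequence.

\begin{theorem}\label{t.vacuum}
Let $\Omega=\R^3$ and let $Q$ be $\QL$ or $\QB$, with $\gamma\in(-2,1]$. Let $k,n\geq10$
be integers and let $m$ be sufficiently large depending on $k$, $n$, $s$, and $\gamma$.
There is $\epsilon_0>0$ with the following property. If $\fin\geq0$ and
$\epsilon:=\|\fin(x,v+x)\|_X\leq\epsilon_0$, then \eqref{e.main} has a global
nonnegative classical solution, and there is a function $f_\infty$ such that
\[
 f(t,x,v)\lesssim\epsilon\br{(1+t)v-x}^{-m},\qquad
 \|f(t,x+tv,v)-f_\infty(x,v)\|_{L^\infty}\lesssim\epsilon^2(1+t)^{-2-\gamma}.
\]
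It is the only nonnegative classical solution for which $f(t,x,v+\frac x{1+t})$ is
bounded in $X$ on bounded time intervals.
\end{theorem}

The hypothesis holds when $\fin$ is small in $H^k(\R^6)$ with a large polynomial weight
in $(x,v)$. Stability of vacuum goes back to Illner and Shinbrot \cite{IlSh} for hard
spheres. It was proved for the Landau equation by Luk \cite{Luk} when $\gamma\in(-2,0)$
and by Chaturvedi \cite{Ch3} for hard potentials, and for the non-cutoff Boltzmann
equation by Chaturvedi \cite{Ch2} for moderately soft potentials. Theorem
\ref{t.vacuum} improves on \cite{Luk,Ch3,Ch2} in two ways. It replaces their Gaussian or
exponential weights by polynomial ones, and it removes the restriction $\gamma+2s>0$ of
\cite{Ch2}. For inverse power laws, where $\gamma=1-4s$, the range grows from $s<1/2$ to
$s<3/4$. The condition $\gamma>-2$ is natural, since the behavior is different for
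softer potentials \cite{CL,Li}.

\subsection{Notation}
We write $A\lesssim B$ for $A\leq CB$, where $C$ may depend on $k,n,m,s,C_b$ and on
auxiliary exponents. The symbol $\partial^\alpha$ denotes a derivative in $(x,v)$, and
\[
 \|f\|_{H^{i,j}}^2=\sum_{|\alpha|\leq i}\|\vv^j\partial^\alpha f\|_{L^2}^2,\qquad
 \|f\|_{C^i_j}=\sum_{|\alpha|\leq i}\|\vv^j\partial^\alpha f\|_{L^\infty}.
\]
For non-integer $i$ we use $\|f\|_{H^{i,j}}=\|\vv^jf\|_{H^i}$. For functions of $v$ alone,
all norms are taken in $v$. We put $\delta_zf=f(\cdot+z)-f$ and
$\delta_z^2f=\delta_zf+\delta_{-z}f$, with translations in $v$. In integrals over $u$ we
write $r=|u-v|$. Throughout,
\[
 \ell=2n+20,\qquad \kappa=\lceil(k+1)/2\rceil\geq6,\qquad \nu=(1+s)/2 .
\]

\subsection{Outline}
Section \ref{s.est} states the estimates on $Q$. Section \ref{s.lwp} deduces Theorem
\ref{t.main} from them, and Section \ref{s.proofs} proves them. Theorem \ref{t.vacuum}
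is proved in Section \ref{s.vacuum}.

\section{Estimates on the collision operators}\label{s.est}

The estimates must survive a truncation of the kernel. We therefore replace the factor
$r^\gamma$ in both operators by any positive $\psi\in C^1(0,\infty)$ with
\be\label{e.psi}
 \tfrac12\leq\psi(1)\leq1,\qquad -2\leq r\psi'(r)/\psi(r)\leq1 .
\ee
All constants are uniform in $\psi$. Note that
$\min\{r,r^{-2}\}\lesssim\psi(r)\lesssim r+r^{-2}$, and that
$\xi^{-2}\psi(r)\leq\psi(\xi r)\leq\xi\psi(r)$ for $\xi\geq1$. Splitting at $r=1$ gives
\be\label{e.conv}
 \psi*|g|\lesssim\vv\|g\|_{L^{\infty,7}},\qquad
 \|\vv^{-3}\psi*|g|\|_{L^2}\lesssim\|g\|_{L^{2,5}},\qquad
 (|\cdot|^2\psi)*|g|\lesssim\vv^3\|g\|_{L^{1,3}} .
\ee
Given $v$ and a fixed $\epsilon\in(0,1/10]$, let $U=\{u:\uu\leq\epsilon\vv\}$. Outside
$U$ we have $\vv+r\lesssim\uu$, so for $p\geq0$,
\be\label{e.tail}
 \int_{U^c}|g(u)|\psi(r)\uu^p\dd u\lesssim\|g\|_{L^{\infty,p+5}} .
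\ee

\subsection{Carleman decomposition}
The usual symmetrization of $b$ does not change $\QB(f,f)$, so we assume that $b$ is
supported in $\theta\leq\pi/2$. Let $\varphi=\theta/2\in(0,\pi/4]$ and
$\dd\beta(\varphi)=2\pi b(\cos\theta)\sin\theta\dd\theta$. Then
$\dd\beta\lesssim\varphi^{-1-2s}\dd\varphi$, and
$\bar\beta:=\int\sin^2\varphi\dd\beta\lesssim1$.

Let $\cM^u_\xi f(v)$ be the mean of $f$ over the circle
$\{v+z:z\perp u-v,\ |z|=\xi r\}$. Its points are at distance $r\sqrt{1+\xi^2}$ from $u$.
In polar coordinates about $u$, the operator $\cM^u_\xi$ is a rotation invariant average
composed with a dilation. Hence
\be\label{e.jac}
 \int\cM^u_\xi F(v)\dd v=(1+\xi^2)^{-3/2}\int F\dd v .
\ee
The Carleman decomposition \cite{Car,ADVW,Sil} is $\QB=\Qs+\Qns$. Taking $u=v_*'$ as the
variable of integration, it reads
\be\label{e.car1}
 \Qs(g,f)=\int g(u)\int\Psi\,\big(\cM^u_{\tan\varphi}f-f\big)\dd\beta\dd u,\qquad
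 \Qns(g,f)=(S*g)f,
\ee
where $\Psi=\psi(r/\cos\varphi)/\cos^3\varphi$ and $S=\int(\Psi-\psi)\dd\beta$. By
\eqref{e.psi}, $\psi\leq\Psi\leq\psi/\cos^4\varphi$, so $0\leq S\lesssim\psi$. Taking
$z=v'-v$ as the variable of integration instead,
\be\label{e.car2}
 \Qs(g,f)=\int\delta_zf(v)\,K_g(v,z)\dd z,\qquad
 K_g(v,z)=\int\frac{\psi(|z|/\sin\varphi)}{\sin^3\varphi}\,\cM^{v+z}_{\cot\varphi}g(v)\dd\beta .
\ee
The kernel is even in $z$, and $\partial K_g=K_{\partial g}$ for derivatives at fixed
$z$. Passing to the variable $y\in z^\perp$ with $|y|=|z|\cot\varphi$ gives
\be\label{e.K}
 |K_g(v,z)|\lesssim|z|^{-3-2s}\int_{z^\perp}|g(v+y)|\psi(|y|)|y|^{1+2s}\dd y
 \lesssim|z|^{-3-2s}\vv^4\|g\|_{L^{\infty,7}} .
\ee

The corresponding form of the Landau operator is
\be\label{e.landau}
 \QL(g,f)=\bar a[g]:D_v^2f+\bar c[g]f,\qquad \bar a[g]=a*g,\quad\bar c[g]=c*g .
\ee
Here $a(z)=\psi(|z|)(|z|^2I-z\otimes z)$, $\nabla\cdot a=-2\psi z$, and
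$c=6\psi+2|z|\psi'\in[2\psi,8\psi]$. The coefficients are bounded by \eqref{e.conv}.
Both operators obey $\partial Q(g,f)=Q(\partial g,f)+Q(g,\partial f)$.

\subsection{Known estimates and their variants}

\begin{lemma}[Interpolation]\label{l.interp}
If $0\leq i<k$, $j\geq0$, and $m\geq2jk/(k-i)$, then $\|f\|_{H^{i,j}}\lesssim\|f\|_X$. In
particular, $\|f\|_{C^\kappa_\ell}\lesssim\|f\|_X$ for large $m$.
\end{lemma}
\begin{proof}
Combine the standard inequality
$\|f\|_{H^{i,j}}\lesssim\|f\|_{H^k}^{i/k}\|f\|_{L^{2,jk/(k-i)}}^{1-i/k}$ with
$\|f\|_{L^{2,m/2}}^2\leq\|f\|_{L^1}\|f\|_{L^{\infty,m}}$. The last claim follows from the
Sobolev embedding, since $\kappa+7/2<k$.
\end{proof}

\begin{lemma}[Ellipticity]\label{l.ell}
If $0\leq g\leq R\vv^{-7}$ and $\rho=\int g\dd v$, then
$\bar a[g](v)\geq c_R\,\rho^3\vv^{-2}I$.
\end{lemma}
\begin{proof}
Let $\rho>0$ and fix a unit vector $e$. Choose $r_1=C_R\rho^{-1/4}\geq1$ and
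$r_0=c_R\rho^{1/2}\leq1$ so that $g$ has mass at most $\rho/4$ outside $B_{r_1}$, and at
most $\rho/4$ within distance $r_0$ of the line $v+\R e$. On the remaining set,
$a(v-u)e\cdot e=\psi(r)|(v-u)\times e|^2\gtrsim r_0^3r_1^{-2}\vv^{-2}$.
\end{proof}

\begin{lemma}[Upper bounds]\label{l.upper}
For $f,g:\R^3\to\R$ and either operator,
\be\label{e.up1}
 \|Q(g,f)\|_{L^{2,n}}\lesssim\|g\|_{L^{2,n+10}}\|f\|_{C^2_\ell},\qquad
 \|Q(g,f)\|_{L^\infty}\lesssim\|g\|_{L^{\infty,\ell}}\|f\|_{C^2_\ell}.
\ee
Moreover,
\be\label{e.up2}
 \|\QL(g,f)\|_{L^{2,n}}\lesssim\|g\|_{L^{\infty,\ell}}\|f\|_{H^{2,n+3}},\qquad
 \|\QB(g,f)\|_{L^{2,n}}\lesssim\|g\|_{L^{\infty,\ell}}\|f\|_{H^{2\nu,n+4}}.
\ee
\end{lemma}

The next estimate is a variant of the barrier estimate of Golding, Henderson, and
Silvestre \cite{GHS}; see also \cite{IMS}. They use a weaker norm on the right-hand
side. We give a proof because we need uniformity in the kernel.

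\begin{proposition}[Barrier estimate]\label{p.barrier}
Let $m\geq10$. If $f\in C^2(\R^3)$ satisfies $0\leq f\leq\Lambda\br{\cdot}^{-m}$, with
equality in the upper bound at $v$, then $Q(f,f)(v)\leq C\|f\|_{L^{\infty,7}}f(v)$.
\end{proposition}

\subsection{New estimates}
The first estimate says that the linearized operator loses no moments around any
nonnegative function. A similar absorption is used near Maxwellians in \cite{AMSY}. Set
$\cD_f(h)=\int\vv^{2n}\bar a[f]\nabla h\cdot\nabla h\dd v$ if $Q=\QL$, and $\cD_f(h)=0$ if
$Q=\QB$.

\begin{proposition}[Linearized estimate]\label{p.lin}
If $f,h\in C^2_\ell(\R^3)$ and $f\geq0$, then
\[
 \int\vv^{2n}h\,\big(Q(f,h)+Q(h,f)\big)\dd v
 \leq-\cD_f(h)+C\|f\|_{C^2_\ell}\|h\|_{L^{2,n}}^2 .
\]
\end{proposition}

The second concerns the remaining terms in the Leibniz formula. For $f=f(x,v)$, define
\[
 \Theta(x)=\sum_{1\leq|\alpha|\leq2}\|\partial^\alpha f(x,\cdot)\|_{L^{1,3}},\qquad
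 J=\sum_{|\alpha|\leq k-1}\int\Theta^2\vv^{2n+6}|\nabla_v\partial^\alpha f|^2\dd v\dd x .
\]

\begin{proposition}[Commutator estimate]\label{p.comm}
Let $f\in\cS\cap L^1$, let $m$ be large, and let $\alpha=\alpha'+\alpha''$ with
$\alpha',\alpha''\neq0$ and $|\alpha|\leq k$. Then
\[
 \Big|\int\vv^{2n}\,Q(\partial^{\alpha'}f,\partial^{\alpha''}f)\,\partial^\alpha f\dd v\dd x\Big|
 \lesssim\big(1+\|f\|_{C^\kappa_\ell}\big)\|f\|_X^2+J .
\]
When $Q=\QB$, the term $J$ may be omitted.
\end{proposition}

The last estimate is the one that controls $J$, and hence \eqref{e.bad}. To treat both
theorems at once, we consider from now on the equation
\be\label{e.lam}
 \partial_tf+v\cdot\nabla_xf=\lambda(t)Q(f,f),\qquad
 \lambda(t)=(1-t)^\zeta,\qquad t\in[0,1),
\ee
where $\zeta\in(-1,2]$ is fixed. Theorem \ref{t.main} corresponds to $\zeta=0$.

\begin{proposition}[Filling of vacuum]\label{p.fill}
Let $Q=\QL$ and $T<1$. Let $0\leq f\in C^1([0,T];\cS)$ solve \eqref{e.lam}, with
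$\sup_t\|f(t)\|_{C^6_{40}}\leq R$. Then, with $\rho=\int f\dd v$ and $P=2112$,
\[
 t(1-t)\,\Theta(t,x)\leq C_R\,\rho(t,x)^{1/P}\qquad\text{on }[0,T]\times\Omega .
\]
\end{proposition}

\section{Existence and uniqueness: Theorem \ref{t.main}}\label{s.lwp}

\subsection{Proof of existence}
We begin with the a priori estimate. Put
\[
 \eta(t)=t(1-t),\qquad\varepsilon=\tfrac14\min\{1,1+\zeta\},\qquad
 \omega=1+\lambda\eta^{-2\varepsilon},
\]
and note that $\omega\in L^1(0,1)$.

\begin{proposition}\label{p.apriori}
Let $T<1$, and let $0\leq f\in C^1([0,T];\cS)$ solve \eqref{e.lam} with $f(0)\in L^1$. For
every $m\geq10$,
\be\label{e.ap1}
 \|f(t)\|_{L^{\infty,m}}\leq\|f(0)\|_{L^{\infty,m}}
 \exp\Big(C\int_0^t\lambda\|f\|_{L^{\infty,7}}\Big).
\ee
If $m$ is large depending on $k,n,s,\zeta$, and $\sup_t\|f(t)\|_{C^\kappa_\ell}\leq R$, then
\be\label{e.ap2}
 \|f(t)\|_X\leq\|f(0)\|_X\exp\Big(C_R\int_0^t\omega\Big).
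\ee
\end{proposition}

\begin{proof}
The function $\Lambda(t)=\max\vv^mf(t)$ is Lipschitz. For almost every $t$, its
derivative equals $\vv^m\partial_tf$ at a maximum point, where $\nabla_xf=0$. Thus
Proposition \ref{p.barrier} gives $\Lambda'\leq C\lambda\|f\|_{L^{\infty,7}}\Lambda$, and
\eqref{e.ap1} follows. By \eqref{e.up1} and the Sobolev embedding in $v$, $Q(f,f)$ is
integrable in $(x,v)$. Its integral is zero, so integration along characteristics shows
that $\|f(t)\|_{L^1}$ is constant.

It remains to estimate the $H^{k,n}$ norm. Constants now depend on $R$. Apply
$\partial^\alpha$ to \eqref{e.lam}, multiply by $\vv^{2n}\partial^\alpha f$, integrate, and sum
over $|\alpha|\leq k$. The transport term contributes at most $C\|f\|_{H^{k,n}}^2$. We bound
$Q(f,\partial^\alpha f)+Q(\partial^\alpha f,f)$ by Proposition \ref{p.lin} at each $x$ (for
$\alpha=0$, half of this expression appears). The other terms are covered by Proposition
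\ref{p.comm}. With $\cD=\sum_{1\leq|\alpha|\leq k}\int\cD_f(\partial^\alpha f)\dd x$, we find
\be\label{e.energy}
 \frac12\frac{\dd}{\dd t}\|f\|_{H^{k,n}}^2\leq C(1+\lambda)\|f\|_X^2+\lambda(CJ-\cD).
\ee
For $\QB$ the last term is absent, and \eqref{e.ap2} follows from Gr\"onwall's inequality.

Let $Q=\QL$. Since $\Theta\lesssim1$, Proposition \ref{p.fill} yields
$\Theta^2\lesssim\Theta^\varepsilon\lesssim\eta^{-\varepsilon}\rho^{\varepsilon/P}$. Therefore
\[
 \Theta^2\vv^6\lesssim\eta^{-\varepsilon}\big(1+\rho^3\vv^L\big),\qquad L=18P/\varepsilon .
\]
Let $F=\partial^\alpha f$ with $|\alpha|\leq k-1$. As $\rho$ does not depend on $v$, integration
by parts in $v$ gives
\begin{align*}
 \int\rho^3\vv^{2n+L}|\nabla_vF|^2\dd v\dd x
 &\lesssim\int\rho^3\vv^{2n+L}\big(|F||\Delta_vF|+F^2\big)\dd v\dd x\\
 &\lesssim\|\rho^{3/2}\vv^{n-1}\Delta_vF\|_{L^2}\|F\|_{L^{2,n+L+1}}+\|F\|_{L^{2,n+L}}^2\\
 &\lesssim\cD^{1/2}\|f\|_X+\|f\|_X^2 .
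\end{align*}
The last line uses Lemma \ref{l.ell} for the factor with $\Delta_vF$, and Lemma
\ref{l.interp} for the factors with $F$. By Young's inequality,
$CJ\leq\cD+C'\eta^{-2\varepsilon}\|f\|_X^2$. Inserting this in \eqref{e.energy}, we obtain
$\frac{\dd}{\dd t}\|f\|_X^2\lesssim\omega\|f\|_X^2$, which proves \eqref{e.ap2}.
\end{proof}

Proposition \ref{p.fill} uses the nonlinear equation itself, so we approximate by
nonlinear problems. For $N\geq1$, let $Q_N$ be the operator with
\[
 \psi_N(r)=(r^2+N^{-2})^{\gamma/2}\br{r/N}^{-2-\gamma},\qquad
 \beta_N=\beta\,1_{\{\varphi\geq1/N\}} .
\]
The function $\psi_N$ satisfies \eqref{e.psi}. For fixed $N$, the kernels $\psi_N$, $a$, and
$c$ are bounded, and $\beta_N$ has finite mass $|\beta_N|$.

\begin{lemma}\label{l.trunc}
Let $0\leq\fin\in\cS$. Equation \eqref{e.lam} with $Q=Q_N$ has a nonnegative solution
$f\in C^1([0,T_N);\cS)$ with $f(0)=\fin$, where either $T_N=1$ or $\|f(t)\|_{H^{10,2}}$ is
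unbounded on $[0,T_N)$.
\end{lemma}

\begin{proof}
We work on a compact subinterval of $[0,1)$, and constants depend on it and on $N$.
Given $0\leq g\in C([0,T];\cS)$, let $f$ solve, with $f(0)=\fin$,
\[
 (\partial_t+v\cdot\nabla_x)f=\lambda Q_N(g,f)\qquad\text{or}\qquad
 (\partial_t+v\cdot\nabla_x)f=\lambda Q_N^+(g,g)-\lambda|\beta_N|(\psi_N*g)f,
\]
in the Landau and Boltzmann cases, respectively. Here $Q_N^+$ is the gain term. The second
equation is solved along characteristics. The first is a linear degenerate parabolic
equation as in \cite{OR}. It is solved by adding a small multiple of $\Delta_{x,v}$ and
cutting off the coefficient $v$, since the estimate below is uniform in this
regularization. In both cases $f\geq0$.

At each $x$, the derivative $\partial^\alpha$ of any of the coefficients $\bar a[g]$,
$\bar c[g]$, $\psi_N*g$ is bounded by $C\|\partial^\alpha g\|_{L^{2,2}_v}$. By \eqref{e.jac},
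Minkowski's inequality, and the two forms \eqref{e.car1} and \eqref{e.car2},
$\|Q_N^+(g,h)\|_{L^2_v}$ is bounded both by $C\|g\|_{L^1_v}\|h\|_{L^2_v}$ and by
$C\|g\|_{L^2_v}\|h\|_{L^1_v}$. Since $\vv^j\lesssim\br{v'}^j+\br{v_*'}^j$, it follows that
\[
 \|Q_N^+(g,h)\|_{L^{2,j}_v}\lesssim\|g\|_{L^{2,2}_v}\|h\|_{L^{2,j}_v}+\|g\|_{L^{2,j}_v}\|h\|_{L^{2,2}_v}.
\]
We now use the Leibniz rule, with $H^2_x\subset L^\infty_x$ on the factor carrying fewer
derivatives. The term with no derivative on $\bar a[g]$ is integrated by parts, and the
term with exactly one is handled by the identity \eqref{e.olei} below. For $i\geq10$ and
$j\geq2$, this gives
\[
 \frac{\dd}{\dd t}\|f\|_{H^{i,j}}\lesssim
 \big(1+\|f\|_{H^{i,2}}+\|g\|_{H^{i,2}}\big)\big(\|f\|_{H^{i,j}}+\|g\|_{H^{i,j}}\big).
\]
When $j=2$ and $i\geq11$, the first factor may be taken with $i-1$ in place of $i$.

Iterate the map $g\mapsto f$, starting from $\fin$. The iterates are bounded in $H^{10,2}$
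on a time interval determined by $\|\fin\|_{H^{10,2}}$. On the same interval, Gr\"onwall's
inequality bounds them in each $H^{i,2}$, by induction on $i$, and then in each $H^{i,j}$.
The $L^{2,2}$ norms $d_p$ of successive differences satisfy $d_{p+1}'\lesssim d_{p+1}+d_p$
and $d_{p+1}(0)=0$, so they are summable. The limit is a solution, and it can be restarted
as long as its $H^{10,2}$ norm stays bounded.
\end{proof}

\begin{proposition}\label{p.exist}
Let $m$ be large. There is a constant $C_0$ with the following property. If
$0\leq\fin\in X$, $R>0$, and $T\in(0,1]$ satisfy
\be\label{e.cond}
 C_0\|\fin\|_X\exp\Big(C_R\int_0^T\omega\Big)<R,
\ee
then \eqref{e.lam} has a nonnegative classical solution on $[0,T)$ with $f(0)=\fin$ and
$\|f(t)\|_X\lesssim\|\fin\|_X\exp(C_R\int_0^T\omega)$. If $\fin\in\cS$, then $f(t)\in\cS$.
\end{proposition}

\begin{proof}
By mollifying and cutting off in $v$, choose $0\leq\fin^N\in\cS$ converging locally
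uniformly to $\fin$, with $\|\fin^N\|_X\lesssim\|\fin\|_X$. Let $f_N$ be given by Lemma
\ref{l.trunc}. Suppose that $\|f_N\|_{C^\kappa_\ell}\leq R$ on $[0,t]$, with
$t<\min\{T,T_N\}$. By \eqref{e.ap2} and Lemma \ref{l.interp}, this norm is then at most the
left-hand side of \eqref{e.cond}, for a suitable $C_0$. By continuity, the bound holds up to
time $\min\{T,T_N\}$. Hence $f_N$ is bounded in $X$, and $T_N\geq T$.

By \eqref{e.up1}, $\partial_tf_N$ is bounded on compact time intervals. A subsequence
therefore converges locally uniformly, with its $(x,v)$-derivatives up to order two, to a
function $f\geq0$ obeying the same bounds. By dominated convergence in \eqref{e.car1} or
\eqref{e.landau}, $Q_N(f_N,f_N)\to Q(f,f)$ pointwise, and $Q(f,f)$ is continuous. Thus $f$
is a classical solution.

If $\fin\in\cS$, take $\fin^N=\fin$. Then \eqref{e.ap1} bounds $f_N$ in every
$L^{\infty,m'}$. For $k'\geq11$ we have $\lceil(k'+1)/2\rceil+7/2<k'-1$. So, by Lemma
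\ref{l.interp}, a bound in $H^{k'-1,n}$ provides the constant $R$ needed to apply
\eqref{e.ap2} with $k'$ in place of $k$. By induction and interpolation, $f_N$ is bounded in
every $H^{i,j}$, uniformly in $N$.
\end{proof}

To prove the existence part of Theorem \ref{t.main}, take $\zeta=0$ and
$R=1+2C_0\|\fin\|_X$. Then \eqref{e.cond} holds once $T$ is so small that the exponential
is at most $2$. Halving $T$ gives a closed time interval.

\subsection{Proof of uniqueness}\label{s.unique}
Let $f$ and $g$ be nonnegative classical solutions of \eqref{e.main} or \eqref{e.lam} that
are bounded in $X$. Set $h=f-g$ and $\bar f=(f+g)/2\geq0$. Then
\[
 Q(f,f)-Q(g,g)=Q(\bar f,h)+Q(h,\bar f).
\]
Multiply the equation for $h$ by $\vv^{2n}h$ and integrate. Proposition \ref{p.lin}, applied
at each $x$, and Lemma \ref{l.interp} give
\[
 \frac{\dd}{\dd t}\|h\|_{L^{2,n}}^2\lesssim\lambda\|\bar f\|_X\|h\|_{L^{2,n}}^2 .
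\]
Gr\"onwall's inequality yields uniqueness and the Lipschitz dependence. This completes the
proof of Theorem \ref{t.main}. \qed

\section{Proof of the estimates on the collision operators}\label{s.proofs}

For $\QB$ we assume that $\beta$ has finite mass. No constant depends on that mass, so the
general case follows by applying the result to $\beta_N$ and letting $N\to\infty$.

\subsection{Upper bounds: proof of Lemma \ref{l.upper}}
The bounds for $\QL$ and $\Qns$ follow at once from \eqref{e.conv}, so we consider $\Qs$.
If $z\perp u-v$ and $|t|\leq1$, then $r\leq|u-(v+tz)|$. Hence
\be\label{e.geom}
 |v|\leq2|u|+|v+tz|,\qquad\text{and so}\qquad\vv\lesssim\uu\br{v+tz}.
\ee
The quantity $\cM^u_{\tan\varphi}f-f$ is the mean of $\frac12\delta_z^2f$ over such $z$ with
$|z|=r\tan\varphi$. By Taylor's theorem, \eqref{e.geom}, and \eqref{e.conv},
\[
 |\Qs(g,f)(v)|\lesssim\|f\|_{C^2_\ell}\vv^{-n-5}\int|g(u)|\uu^{n+5}\psi(r)r^2\dd u
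 \lesssim\vv^{-n-2}\|g\|_{L^{1,n+8}}\|f\|_{C^2_\ell}.
\]
This proves \eqref{e.up1}.

Next, let $\Qs^0$ be the part of the integral \eqref{e.car2} over $|z|\leq1$. By
\eqref{e.geom} and \eqref{e.K},
\[
 \vv^n|K_g(v,z)|\lesssim\vv^{-4}\br{v+z}^{n+4}K_{\br{\cdot}^{n+4}|g|}(v,z)
 \lesssim\br{v+z}^{n+4}|z|^{-3-2s}\|g\|_{L^{\infty,\ell}} .
\]
We use this for the term $f(v+z)$ and \eqref{e.K} for the term $f(v)$. Minkowski's
inequality then gives
\be\label{e.far}
 \|\QB(g,f)-\Qs^0(g,f)\|_{L^{2,n}}\lesssim\|g\|_{L^{\infty,\ell}}\|f\|_{L^{2,n+4}} .
\ee
For $|z|\leq1$, interpolation between integer orders yields
\be\label{e.diff}
 \|\delta_zf\|_{L^{2,j}}\lesssim|z|^\nu\|f\|_{H^{\nu,j}},\qquad
 \|\delta^2_zf\|_{L^{2,j}}\lesssim|z|^{2\nu}\|f\|_{H^{2\nu,j}} .
\ee
Since $K_g$ is even in $z$ and $\nu>s$,
\[
 \|\Qs^0(g,f)\|_{L^{2,n}}\lesssim\|g\|_{L^{\infty,7}}\int_{B_1}
 \frac{\|\delta_z^2f\|_{L^{2,n+4}}}{|z|^{3+2s}}\dd z
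 \lesssim\|g\|_{L^{\infty,7}}\|f\|_{H^{2\nu,n+4}} .
\]
This proves \eqref{e.up2}. \qed

\subsection{Barrier estimate: proof of Proposition \ref{p.barrier}}
We first record how the operators act on powers of $\vv$. Let $w=\vv^p$ with $p\in\R$, and
$\xi=\uu/\vv$. A direct computation gives
\be\label{e.wL}
\begin{split}
 a(v-u):D^2w&=\psi(r)w\Big(\frac{2pr^2}{\vv^2}+p(p-2)\frac{|u\times v|^2}{\vv^4}\Big)
 =\psi(r)w\,\big(2p+O(\xi+\xi^2)\big),\\
 (\nabla\cdot a)(v-u)\cdot\nabla w&=\psi(r)w\,\big(-2p+O(\xi+\xi^2)\big).
\end{split}
\ee
For the Boltzmann operator, define
\[
 \Gamma_p(u,v)=\int\Big(\Psi\,\vv^p\,\cM^u_{\tan\varphi}\br{\cdot}^{-p}(v)-\psi(r)\Big)\dd\beta,
\]
so that $\QB(g,\br{\cdot}^{-p})(v)=\vv^{-p}\int g(u)\Gamma_p(u,v)\dd u$.

\begin{lemma}\label{l.weight}
Let $p\geq10$. If the constant $\epsilon$ defining $U$ is small enough, depending only on
$p$, then:
\begin{enumerate}
\item[(i)] $\Gamma_p\leq-\frac12\b ar\beta\,\psi(r)$ for $u\in U$, and
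$\Gamma_p\lesssim\psi(r)\uu^{p+2}$ for $u\notin U$;
\item[(ii)] if $u\in U$, $0\leq j\leq p$, and $v^+$ lies on the circle defining
$\cM^u_{\cot\varphi}$ at $v$, then $\vv^j\leq\frac54\sin^j\varphi\,\br{v^+}^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u\in U$, $z\perp u-v$, and $|z|=r\tan\varphi$. Then $v\cdot z=u\cdot z$ and
$r^2=\vv^2(1+O(\epsilon))$, so
\[
 \frac{\br{v+z}^2}{\vv^2}=\frac1{\cos^2\varphi}+\frac{2u\cdot z}{\vv^2}+O(\epsilon\sin^2\varphi).
\]
The middle term is $O(\epsilon\sin\varphi)$ and has mean zero on the circle. By Taylor's
theorem,
\[
 \vv^p\cM^u_{\tan\varphi}\br{\cdot}^{-p}(v)\leq\cos^p\varphi+C_p\epsilon\sin^2\varphi .
\]
Since $\Psi\leq\psi/\cos^4\varphi$ and $\cos^{p-4}\varphi\leq1-\sin^2\varphi$, the first part of
(i) follows for small $\epsilon$. For the second part, the Hessian of $\br{\cdot}^{-p}$ is
bounded, so $\Gamma_p\lesssim\psi(r)(1+\vv^pr^2)$; and $\vv+r\lesssim\uu$ outside $U$.

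For (ii), note that $r\geq(1-\epsilon)\vv$ and $|v^+-u|=r/\sin\varphi$. Thus
$\br{v^+}\geq(1-2\epsilon)\vv/\sin\varphi$, and it suffices to take $\epsilon\leq1/(10p)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.barrier}]
Let $w=\br{\cdot}^{-m}$. For any $g\geq0$ we have $Q(g,f)(v)\leq\Lambda Q(g,w)(v)$, because
$\Lambda w$ touches $f$ from above at $v$.

\smallskip\noindent\textbf{The Landau case.} By \eqref{e.wL},
\[
 \QL(f,f)(v)\leq f(v)\int f(u)\psi(r)\big(8-2m+C(\xi+\xi^2)\big)\dd u .
\]
The integrand is nonpositive on $U$ when $\epsilon$ is small. The integral over $U^c$ is at
most $C\|f\|_{L^{\infty,7}}$ by \eqref{e.tail}.

\smallskip\noindent\textbf{The Boltzmann case.} Take $\epsilon$ from Lemma \ref{l.weight} with
$p=m$. Let $f_1=f1_U$, $f_2=f-f_1$, and $I=\bar\beta f(v)\int f_1(u)\psi(r)\dd u$. We write
\[
 \QB(f,f)=\QB(f_1,f)+\QB(f_2,f_1)+\QB(f_2,f_2)
\]
and evaluate at $v$. By Lemma \ref{l.weight}.(i), the first term is at most $-I/2$. For the
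second, use $f_1(v)=0$, the form \eqref{e.car2}, the bound $f_2\leq\Lambda w$, and Lemma
\ref{l.weight}.(ii):
\[
 \QB(f_2,f_1)(v)\leq\frac54f(v)\int f_1(u)\psi(r)\dd u\int\sin^{m-4}\varphi\dd\beta\leq\frac5{16}I .
\]
Here we used $\sin^2\varphi\leq1/2$ and $m\geq10$. So the first two terms have a nonpositive
sum.

For the third term, we claim that $\delta_z^2f_2(v)\leq Cf(v)|z|^2$. If $|z|\leq\vv/2$, this
follows from $f_2\leq\Lambda w$ and Taylor's theorem for $w$. Otherwise it follows from
$f_2\leq\Lambda(\epsilon\vv)^{-m}$. Hence \eqref{e.car1} and \eqref{e.tail} give
\[
 \QB(f_2,f_2)(v)\leq Cf(v)\int_{U^c}f(u)\psi(r)(1+r^2)\dd u\leq C\|f\|_{L^{\infty,7}}f(v).\qedhere
\]
\end{proof}

\subsection{Linearized estimate: proof of Proposition \ref{p.lin}}
Let $H=\vv^nh$.

\smallskip\noindent\textbf{The Landau case.} By \eqref{e.conv},
$\|\QL(h,f)\|_{L^{2,n}}\lesssim\|h\|_{L^{2,5}}\|f\|_{C^2_\ell}$, which handles the second term.
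For the first, put $w=\vv^{2n}$ and integrate by parts:
\[
 \int wh\,\QL(f,h)\dd v=-\cD_f(h)+\frac12\int h^2
 \Big(\bar a[f]:D^2w+2(\nabla\cdot\bar a[f])\cdot\nabla w+\bar c[f]w\Big)\dd v .
\]
By \eqref{e.wL} and $f\geq0$, the expression in parentheses is at most
\[
 w\int f(u)\psi(r)\big(8-4n+C(\xi+\xi^2)\big)\dd u\leq C\|f\|_{L^{\infty,7}}\,w .
\]
As before, we dropped the contribution of $U$ and used \eqref{e.tail} on $U^c$.

\smallskip\noindent\textbf{The Boltzmann case.} Take $\epsilon$ from Lemma \ref{l.weight} with
$p=2n$, and set
\[
 I=\bar\beta\iint f(u)\psi(r)H(v)^2\dd u\dd v .
\]
For any point $v^+$,
\[
 \vv^{2n}h(v)h(v^+)\leq\frac12H(v^+)^2+\frac12H(v)^2\frac{\vv^{2n}}{\br{v^+}^{2n}} .
\]
Also, \eqref{e.jac} shows that $\int\Psi\,\cM^u_{\tan\varphi}(H^2)\dd v=\int\psi(r)H^2\dd v$.
Inserting these in \eqref{e.car1}, and then using Lemma \ref{l.weight}.(i) and
\eqref{e.tail}, we obtain
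\be\label{e.good}
 \int\vv^{2n}h\,\QB(f,h)\dd v\leq\frac12\iint f(u)\Gamma_{2n}(u,v)H(v)^2\dd u\dd v
 \leq-\frac I4+C\|f\|_{L^{\infty,\ell}}\|H\|_{L^2}^2 .
\ee

To bound $\QB(h,f)(v)$, split $f=f_1+f_2$ with $f_1=f1_U$; the splitting depends on $v$. We
have $f_2=f$ on $B_{\vv/2}(v)$, and $f_2\lesssim\|f\|_{L^{\infty,\ell}}\vv^{-\ell}$ everywhere.
Hence $|\delta_z^2f_2(v)|\lesssim\|f\|_{C^2_\ell}\vv^{-\ell}|z|^2$ for all $z$. By
\eqref{e.car1} and \eqref{e.conv}, the function $v\mapsto\QB(h,f_2)(v)$ has $L^{2,n}$ norm at
most $C\|f\|_{C^2_\ell}\|h\|_{L^{2,5}}$.

For $f_1$, we use \eqref{e.car2} and Lemma \ref{l.weight}.(ii):
\[
 \int\vv^{2n}|h\,\QB(h,f_1)|\dd v\leq\frac54\int f(u)\int\sin^{n-3}\varphi
 \int\psi\Big(\frac r{\sin\varphi}\Big)|H|\,\cM^u_{\cot\varphi}|H|\dd v\dd\beta\dd u .
\]
Now $\psi(r/\sin\varphi)\leq\psi(r)/\sin\varphi$, and $r/\sin\varphi$ is the distance from $u$
to the circle. By the Cauchy--Schwarz inequality and \eqref{e.jac}, the innermost integral is
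at most
\[
 \Big(\frac1{\sin\varphi}\int\psi(r)H^2\dd v\Big)^{1/2}
 \Big(\sin^3\varphi\int\psi(r)H^2\dd v\Big)^{1/2}=\sin\varphi\int\psi(r)H^2\dd v .
\]
Since $n\geq10$, we have $\frac54\sin^{n-2}\varphi\leq\frac14\sin^2\varphi$. The contribution of
$f_1$ is therefore at most $I/4$, and it is absorbed by \eqref{e.good}. \qed

\subsection{Commutator estimate: proof of Proposition \ref{p.comm}}
Write $G=\partial^{\alpha'}f$, $F=\partial^{\alpha''}f$, and $R=\|f\|_{C^\kappa_\ell}$. Both $G$ and
$F$ have order at most $k-1$. We use Lemma \ref{l.interp} for every norm of order less than $k$.

\smallskip\noindent\textbf{Case one: $|\alpha'|>\kappa$.} Then
$|\alpha''|+2\leq k-\kappa+1\leq\kappa$, so \eqref{e.up1} gives
\[
 \|Q(G,F)\|_{L^{2,n}}\lesssim R\|f\|_{H^{k-1,n+10}}\lesssim R\|f\|_X .
\]

\smallskip\noindent\textbf{Case two: $|\alpha'|\leq\kappa$ and $|\alpha''|\leq k-2$.} For $\QB$,
\eqref{e.up2} gives
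\[
 \|\QB(G,F)\|_{L^{2,n}}\lesssim R\|f\|_{H^{k-2+2\nu,n+4}}\lesssim R\|f\|_X,
\]
because $\nu<1$. The same argument applies to $\QL$ when $|\alpha''|\leq k-3$. If
$|\alpha''|=k-2$, then $|\alpha'|\leq2$, so $|\bar a[G]|\lesssim\Theta\vv^3$. Hence
$\|\bar a[G]:D_v^2F\|_{L^{2,n}}\lesssim J^{1/2}$, while
$\|\bar c[G]F\|_{L^{2,n}}\lesssim R\|f\|_X$.

\smallskip\noindent\textbf{Case three: $|\alpha''|=k-1$.} Now $G=\partial f$ and
$\partial^\alpha f=\partial F$ for a first order derivative $\partial$.

For $\QL$, the term $\bar c[G]F$ is bounded as in case two. For any symmetric matrix $A(x,v)$,
integration by parts gives
\be\label{e.olei}
 \int(A:D_v^2F)\,\partial F=-\int(\nabla_v\cdot A)\cdot\nabla_vF\,\partial F
 +\frac12\int(\partial A)\nabla_vF\cdot\nabla_vF .
\ee
Take $A=\vv^{2n}\bar a[G]$. Then $|\nabla_{x,v}A|\lesssim\Theta\vv^{2n+3}$, so the right-hand side
is bounded by $CJ^{1/2}\|f\|_{H^{k,n}}$.

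For $\QB$ we symmetrize, as in \cite{HW,HSTb}. By \eqref{e.far}, it suffices to bound
\[
 I=\int_{B_1}\iint W(v,z)\,\delta_zF\,\partial F\dd v\dd x\dd z,\qquad W=\vv^{2n}K_G .
\]
The kernel $W$ is even in $z$, and $|\nabla_{x,v}W|\lesssim R\vv^{2n+4}|z|^{-3-2s}$ by
\eqref{e.K}. Average $I$ with the expression obtained from the substitution
$(v,z)\mapsto(v+z,-z)$, and integrate by parts:
\[
 2I=\frac12\iiint\partial W\,(\delta_zF)^2
 -\iiint\big(W(v+z,z)-W(v,z)\big)\,\delta_zF(v)\,\partial F(v+z).
\]
By \eqref{e.diff},
\[
 |I|\lesssim R\|F\|_{H^{\nu,n+2}}^2\int_{B_1}|z|^{2\nu-3-2s}\dd z
 +R\|F\|_{H^{\nu,n+4}}\|\partial F\|_{L^{2,n}}\int_{B_1}|z|^{\nu-2-2s}\dd z .
\]
Both integrals converge, since $\nu>s>2s-1$. As $k-1+\nu<k$, we conclude that
$|I|\lesssim R\|f\|_X^2$. \qed

\subsection{Filling of vacuum: proof of Proposition \ref{p.fill}}
Constants depend on $R$. Fix $(t_0,x_0)$ with $t_0>0$, and write $\eta=t_0(1-t_0)$ and
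$\rho=\rho(t_0,x_0)$. Since $\rho,\Theta\lesssim1$, the claim is trivial if $\rho>\eta^{96}$.
Otherwise, fix any $\delta\in(0,\eta]$ with $\rho\leq\delta^{96}$. On $[t_0-\delta,t_0]$ we have
\be\label{e.lamb}
 \lambda(t_0)\lesssim\lambda(t)\lesssim\lambda(t_0),\qquad
 \eta^2\lesssim\lambda(t)\lesssim\eta^{-1}.
\ee
Set
\[
 q(v)=\tfrac12D_x^2f(t_0,x_0,v),\qquad q(v)[y]=y\cdot q(v)y,\qquad
 \mu=\max_v|q(v)|=|q(v_0)|,
\]
where $|q|$ is the operator norm. The heart of the proof is the bound
\be\label{e.claim}
 \mu^{11}\lesssim\delta\eta^{-9}.
\ee

\smallskip\noindent\textbf{Step one: expansion at time $t_0$.} The function $f(t_0,x_0,\cdot)$
is nonnegative and Lipschitz, with integral $\rho$. Hence
\be\label{e.small}
 f(t_0,x_0,v)\lesssim\rho^{1/4}\leq\delta^{24}.
\ee
Nonnegativity also gives $|\nabla_xf|^2\lesssim f\sup|D_x^2f|$, so
$|\nabla_xf(t_0,x_0,v)|\lesssim\delta^{12}$. Interpolating in $v$ with the $C^6$ bound, we get
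$\|f(t_0,x_0,\cdot)\|_{C^4}\lesssim\delta^8$ and $\|\nabla_xf(t_0,x_0,\cdot)\|_{C^2}\lesssim\delta^6$.
Taking the geometric mean with the decay $\vv^{-40}$,
\be\label{e.small2}
 \|f(t_0,x_0,\cdot)\|_{C^4_{20}}+\|\nabla_xf(t_0,x_0,\cdot)\|_{C^2_{20}}\lesssim\delta^3 .
\ee
Let $E(y,v)=f(t_0,x_0+y,v)-q(v)[y]$ and $d=\delta+|y|$. By Taylor's theorem,
\be\label{e.taylor}
 |\nabla_y^i\nabla_v^jE(y,v)|\lesssim d^{3-i}\vv^{-20}\qquad\text{for }i+j\leq2 .
\ee
Taking $|y|=\delta$ and using $f\geq0$, we find $q\geq-C\delta I$. If $\mu\leq C'\delta$, then
\eqref{e.claim} holds. So we may assume that $\mu>C'\delta$, with $C'$ as large as we like. Then
$\mu$ is the top eigenvalue of $q(v_0)$, and for some unit vector $e$,
\be\label{e.q}
 q(v_0)\geq\mu\,e\otimes e-C\delta I .
\ee

\smallskip\noindent\textbf{Step two: expansion at earlier times.} By the equation,
$\|\partial_tf(t,x,\cdot)\|_{C^4_{20}}\lesssim\eta^{-1}$ for $t\in[t_0-\delta,t_0]$. With
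\eqref{e.small2}, this gives $\|f(t,x_0+y,\cdot)\|_{C^4_{20}}\lesssim d/\eta$. In each term of
$\nabla_x^i\nabla_v^jQ(f,f)$, at least $2-i$ of the two arguments carry no $x$-derivative. Hence,
by \eqref{e.landau}, \eqref{e.conv}, and \eqref{e.lamb},
\be\label{e.Qsmall}
 \lambda\,|\nabla_x^i\nabla_v^jQ(f,f)|(t,x_0+y,v)\lesssim\eta^{-3}d^{2-i}\vv^{-17}
 \qquad\text{for }i+j\leq2 .
\ee
For $0\leq\tau\leq\delta$, let $F_\tau(v)=f(t_0-\tau,x_0-\tau v_0,v)$. Integrating along
characteristics,
\[
 F_\tau(v)=f\big(t_0,x_0+\tau(v-v_0),v\big)
 -\int_0^\tau\big(\lambda Q(f,f)\big)\big(t_0-\tau',x_0-\tau v_0+(\tau-\tau')v,v\big)\dd\tau'.
\]
At every point appearing here, $d\lesssim\delta\br{v_0}\vv$. Also, each $v$-derivative that falls
on the spatial argument produces a factor at most $\delta$. Setting $Z=\br{v_0}/\eta\geq1$, we
deduce from \eqref{e.taylor} and \eqref{e.Qsmall} that
\be\label{e.F}
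 F_\tau(v)=\tau^2q(v)[v-v_0]+E_\tau(v),\qquad\|E_\tau\|_{C^2_7}\lesssim\delta^3Z^3 .
\ee

\smallskip\noindent\textbf{Step three: the collision operator is positive at $v_0$.} Let
$A=\bar a[F_\tau](v_0)\geq0$. By \eqref{e.F}, $\|F_\tau\|_{L^{\infty,7}}\lesssim\delta^2Z^3$, so
$|A|\lesssim\delta^2Z^6$. By \eqref{e.F} and \eqref{e.q},
\[
 D^2F_\tau(v_0)\geq2\tau^2\mu\,e\otimes e-C\delta^3Z^3I .
\]
To bound $Ae\cdot e$ from below, take a unit vector $e'\perp e$ and $r_0=c\mu$ with $c$ small.
Let $B$ be the ball of radius $r_0/2$ centered at $v_0+r_0(e+e')$. For $v\in B$,
\[
 |v-v_0|\leq2r_0,\qquad|(v-v_0)\cdot e|\geq r_0/2,\qquad|(v-v_0)\times e|\geq r_0/2 .
\]
Thus $a(v_0-v)e\cdot e\gtrsim r_0^3$ on $B$. Since $q$ is Lipschitz, \eqref{e.q} gives
\[
 q(v)[v-v_0]\geq\tfrac14\mu r_0^2-C(\delta+r_0)r_0^2\geq\tfrac18\mu r_0^2\qquad\text{on }B,
\]
provided that $c$ is small and $C'$ is large. Because $F_\tau\geq0$, we may restrict the integral
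defining $A$ to $B$. Using \eqref{e.F}, we get $Ae\cdot e\geq c\tau^2\mu^9-C\delta^3Z^3$. As
$\bar c[F_\tau]F_\tau\geq0$, it follows that
\[
 \QL(F_\tau,F_\tau)(v_0)\geq A:D^2F_\tau(v_0)\geq c\tau^4\mu^{10}-C\delta^5Z^9 .
\]

\smallskip\noindent\textbf{Step four: conclusion.} Integrate the equation along the
characteristic through $(t_0,x_0,v_0)$. By \eqref{e.small}, \eqref{e.lamb}, and
$F_\delta(v_0)\geq0$,
\[
 C\delta^{24}\geq f(t_0,x_0,v_0)\geq\int_0^\delta\lambda(t_0-\tau)\QL(F_\tau,F_\tau)(v_0)\dd\tau
 \geq\lambda(t_0)\big(c\delta^5\mu^{10}-C\delta^6Z^9\big).
\]
Since $\lambda(t_0)\gtrsim\eta^2\geq\delta^2$, we obtain $\mu^{10}\lesssim\delta Z^9$. The bound
$\mu\lesssim\br{v_0}^{-40}$ gives $\br{v_0}^9\lesssim1/\mu$, and \eqref{e.claim} follows.

Finally, $|q(v)|\lesssim\mu^{1/2}\vv^{-20}$, and all other terms in $\Theta$ are bounded by
\eqref{e.small2}. Therefore
\[
 \Theta(t_0,x_0)\lesssim\delta^3+\mu^{1/2}\lesssim\eta^{-1}\delta^{1/22}.
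\]
Letting $\delta$ decrease to $\rho^{1/96}$ proves the proposition, as $22\cdot96=P$. \qed

\section{A short proof of the stability of vacuum: Theorem \ref{t.vacuum}}\label{s.vacuum}

We use the classical projective symmetry of free transport; see \cite{Bob} for its role in the
Boltzmann equation. Write $f(t,x,v)=g(\tau,y,w)$, where
\[
 \tau=\frac t{1+t}\in[0,1),\qquad y=\frac x{1+t},\qquad w=(1+t)v-x .
\]
The chain rule and the homogeneity of the kernel give
\[
 (\partial_t+v\cdot\nabla_x)f=(1+t)^{-2}(\partial_\tau+w\cdot\nabla_y)g,\qquad
 Q(f,f)=(1+t)^{-3-\gamma}Q(g,g).
\]
Hence $f$ solves \eqref{e.main} for all $t\geq0$ if and only if $g$ solves \eqref{e.lam} on
$[0,1)$ with
\[
 \zeta=1+\gamma\in(-1,2],\qquad g(0,y,w)=\fin(y,w+y).
\]

Take $R=1$ and $T=1$ in Proposition \ref{p.exist}. Since $\omega\in L^1(0,1)$, condition
\eqref{e.cond} holds when $\epsilon=\|g(0)\|_X$ is small. We obtain a solution with
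$\|g(\tau)\|_X\lesssim\epsilon$ on $[0,1)$. Its $L^{\infty,m}$ bound is the pointwise bound in
Theorem \ref{t.vacuum}. The uniqueness class in the theorem consists of those $f$ for which $g$
is bounded in $X$ on compact subintervals of $[0,1)$, so uniqueness follows from Section
\ref{s.unique}.

It remains to prove convergence. With $w=v-x$, we have $f(t,x+tv,v)=g(\tau,x+\tau w,w)$. By
\eqref{e.up1} and Lemma \ref{l.interp},
\[
 \Big|\frac{\dd}{\dd\tau}g(\tau,x+\tau w,w)\Big|\leq\lambda(\tau)\|Q(g,g)\|_{L^\infty}
 \lesssim\epsilon^2(1-\tau)^{1+\gamma}.
\]
The integral of the right-hand side over $[\tau,1)$ is a constant multiple of
$\epsilon^2(1+t)^{-2-\gamma}$. This gives the limit $f_\infty$ and the stated rate, and completes
the proof of Theorem \ref{t.vacuum}. \qed

\end{document}
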